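\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Dvoretzky's theorem for vector-valued polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that convexity in Dvoretzky's theorem can be replaced by a bound on the degree. If $P$ is a homogeneous polynomial of degree $d$ from $\R^n$ into any real normed space, then $\|P(x)\|$ is constant, up to a factor $1+\eps$, on the unit sphere of a subspace of dimension $c_d\eps^2\log n$. The order in $n$ is optimal. In particular, a bounded set cut out by any number of inequalities $|P_i|\le1$ of degree $d$ has almost spherical sections of this dimension. The main step is the construction of a Gaussian vector for which $\|P\|$ is concentrated.
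\end{abstract}

\section{Introduction}

Dvoretzky's theorem \cite{Dv}, in the form given to it by Milman \cite{M1}, says that a symmetric convex body in $\R^n$ has a $(1+\eps)$-spherical section of dimension $c(\eps)\log n$. The cube shows that $\log n$ cannot be improved. Milman's proof puts the body in a position in which its norm is concentrated, and then takes a random subspace.

Gordon \cite{Go} and Schechtman \cite{S1} showed that one can take $c(\eps)\simeq\eps^2$. Paouris, Valettas and Zinn \cite{PVZ} studied the random version in $\ell_p^n$, using Gaussian inequalities that involve the gradient of the norm instead of its Lipschitz constant. For general norms the estimate was improved in \cite{S2} and \cite{PV}, and Klartag and Moshe \cite{KM} recently reached the optimal order $c(\eps)\simeq1/\log\frac1\eps$. A version for quasi-norms is due to Dilworth \cite{Di}.

The theorem has an algebraic counterpart. A real homogeneous polynomial of odd degree in sufficiently many variables vanishes on a large subspace (Birch \cite{Bi}). If the degree is even, it is a multiple of a power of the Euclidean norm on such a subspace. This was conjectured by Gromov and Milman \cite{M2} and proved by Dol'nikov and Karasev \cite{DK}, by a topological argument which gives no explicit bound.

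Both theories concern sets of the form
\begin{equation}\label{eq:body}
K=\{x\in\R^n: |P_i(x)|\le1 \text{ for all } i\in\mathcal I\},
\end{equation}
where the $P_i$ are homogeneous of degree $d$. The first allows any number of inequalities, but only $d=1$. The second allows any $d$, but only one inequality. Here we remove both restrictions. Equivalently, we study $\|P(x)\|$ for a homogeneous polynomial $P$ with values in an arbitrary normed space.

No triangle inequality is available for this function, even up to a constant, and there is no John position. Nor does a large dimension force concentration: if $\delta$ is small enough, $\max\{|\sum x_i^3|,\delta|x|^3\}$ fluctuates under the standard Gaussian measure by as much as its mean. Our first result says that a good Gaussian measure nevertheless exists. Throughout, $C,c,c_1,\dots$ denote positive constants \emph{depending only on $d$}.

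\begin{theorem}\label{thm:conc}
Let $n\ge C$, let $Y$ be a real normed space and let $P:\R^n\to Y$ be a homogeneous polynomial of degree $d\ge1$ with $P(x)\ne0$ for $x\neq0$. There exist $m\ge cn^{1/(2d+1)}$ and an injective linear map $u:\R^m\to\R^n$ such that $N(x)=\|P(ux)\|$ satisfies
\[
\big(\E N(Z)^q\big)^{1/q}\le C\,\E N(Z)\qquad\text{for some } q\ge c\log n,
\]
where $Z$ is a standard Gaussian vector in $\R^m$. Moreover,
\[
\Pb\big(|N(Z)-\E N(Z)|>\eps\,\E N(Z)\big)\le C\exp(-c\eps^2\log n),\qquad 0<\eps<1.
\]
\end{theorem}

This takes the place of the Dvoretzky--Rogers lemma. Combined with a chaining argument it gives the main result, in which $P$ is arbitrary.

\begin{theorem}\label{thm:dvo}
Let $Y$ be a real normed space and let $P:\R^n\to Y$ be a homogeneous polynomial of degree $d\geq1$. For every $0<\eps<1$ and $1\le k\le c\eps^2\log n$ there are a $k$-dimensional subspace $F\subseteq\R^n$ and $\lambda\ge0$ such that
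\[
\lambda|x|^d\le\|P(x)\|\le(1+\eps)\lambda|x|^d,\qquad x\in F .
\]
\end{theorem}

\begin{corollary}\label{cor:body}
Let $K$ be as in \eqref{eq:body}, with the origin in its interior, and let $1\le k\le c\eps^2\log n$. There is a $k$-dimensional subspace $F$ such that either $F\subseteq K$, or $rB_F\subseteq K\cap F\subseteq(1+\eps)rB_F$ for some $r>0$.
\end{corollary}

The order $\log n$ is optimal for every $d$, and the value $\lambda=0$ cannot be excluded. The error in Theorem \ref{thm:dvo} is relative to $\lambda$, however small $\lambda$ may be, so the statement does not follow from concentration for Lipschitz functions. To our knowledge it is new even in its qualitative form. For $d=1$ it is the estimate of \cite{M1,Go}. We do not obtain the dependence on $\eps$ of \cite{KM}, nor the exact roundness of \cite{DK}.

The proof separates two ways in which concentration can fail. Terms that are odd in some variable have to be cancelled. For this we use a theorem of Borsuk--Ulam type, applied to the covariance of the almost norming functionals. Terms that are even in every variable cannot be cancelled by changes of sign. We show instead that a perturbation of the covariance of the Gaussian vector turns their large deviations into typical values.

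Topological arguments in Dvoretzky-type problems appear in \cite{M2,BIT,DK,KN}. The idea of giving all coordinates the same influence is used in \cite{Ti,PV}. The norms of partial contractions that we use come from the theory of Gaussian chaos \cite{ALM}.

Section 2 collects the tools. In Section 3 we reduce Theorem \ref{thm:conc} to an inequality for decoupled multilinear forms, which is proved in Section 4. Theorem \ref{thm:dvo} and its optimality are the subject of Section 5, and Section 6 contains remarks and questions.

\section{Notation and background material}

We write $|\cdot|$ for the Euclidean norm of a vector or a tensor, and $B_F$ for the Euclidean unit ball of $F$. For a random vector $\xi$ in a normed space, $\|\xi\|_{L_r}=(\E\|\xi\|^r)^{1/r}$. The letters $Z,g,\zeta,w$, with or without indices, denote independent standard Gaussian vectors, and $\gamma$ is the standard Gaussian measure. A homogeneous polynomial has the form $P(x)=B(x^{\otimes d})$, where $B$ is linear and symmetric. We may assume that $Y$ is finite-dimensional.

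Let $\delta_0=1/(4d)$ and $\mathbb G=\{0,\delta_0/d,2\delta_0/d,\dots,\delta_0\}$. Consider a vector-valued polynomial of degree at most $d$ in $a\le 2d$ variables. Each of its coefficients is a linear combination of its values on $\mathbb G^a$, with scalars bounded by $C$. We refer to this fact as \emph{interpolation}.

\subsection{Gaussian random variables}

We use the contraction principle \cite[Chapter 4]{LT} in two forms. Let $\xi_s$ be independent symmetric variables and let $y_s$ be vectors. The $L_r$ norm of $\sum\xi_sy_s$ does not increase when the $|\xi_s|$ are decreased. It is also at least $\min_s\E|\xi_s|$ times the $L_r$ norm of $\sum\epsilon_sy_s$, where the $\epsilon_s$ are random signs.

\begin{lemma}\label{lem:gauss}
\begin{itemize}
\item[\rm i.] If $F$ is a polynomial of degree at most $d$ with values in a normed space and $2\le s\le r$, then $\|F(Z)\|_{L_r}\le C(r/s)^{d/2}\|F(Z)\|_{L_s}$.
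\item[\rm ii.] If $z_a=(Z+Z_a)/\sqrt2$ for $a=1,2$, then $\Pb(z_1\in A,\,z_2\in A)\le\gamma(A)^{4/3}$ for every Borel set $A$.
\item[\rm iii.] If $x_1,\dots,x_r$ are $\delta$-separated, then $\E\max_a\langle x_a,Z\rangle\ge c\delta\sqrt{\log r}$.
\item[\rm iv.] If $T$ is a tensor of order $1\le i\le d$, then $\langle T,Z_1\otimes\dots\otimes Z_i\rangle$ has $L_2$ norm $|T|$, and its $L_r$ norm is at least $c\sqrt r\,|T|$ for $r\ge2$.
\end{itemize}
\end{lemma}

The first two assertions are forms of hypercontractivity, see \cite[Section 3.2]{PG}. The third is Sudakov's inequality \cite[Chapter 3]{LT}. For the last one, condition on $Z_2,\dots,Z_i$.

\subsection{Functional inequalities on Gauss' space}

Pisier's inequality \cite[Theorem 2.2]{Pi} states that
\begin{equation}\label{eq:pis}
\|F(Z)-\E F(Z)\|_{L_r}\le\tfrac\pi2\|DF(Z)[Z_1]\|_{L_r},\qquad r\ge1,
\end{equation}
for smooth $F$ with values in a normed space. Now let $h$ be real-valued, let $G$ be a standard Gaussian matrix with $k$ columns and let $a,b\in S^{k-1}$. For $r\geq 2$,
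\begin{align}
\|h(Z)-\E h(Z)\|_{L_r}&\le C\sqrt r\,\|\nabla h(Z)\|_{L_r},\label{eq:poin}\\
\|h(Ga)-h(Gb)\|_{L_r}&\le C\sqrt r\,|a-b|\,\|\nabla h(Z)\|_{L_r}.\label{eq:incr}
\end{align}
The first estimate is a case of \eqref{eq:pis}, and the second is \cite[Theorem 5.1]{PVZ}. By mollification, both hold for locally Lipschitz $h$ whose gradient has polynomial growth.

The next lemma iterates \eqref{eq:pis}, as in Adamczak and Wolff \cite{AW}.

\begin{lemma}\label{lem:iter}
Let $\xi=Z$ or $\xi=\sin Z$, the sine being taken in each coordinate. If $F$ is a vector-valued polynomial of degree at most $d$, then
\[
\|F(\xi)\|_{L_r}\le C\sum_{i=0}^d\big\|\big(\E D^iF(\xi)\big)[Z_1,\dots,Z_i]\big\|_{L_r}.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:pis}, $\|F(\xi)\|_{L_r}\le\|\E F(\xi)\|+\frac\pi2\|DF(\xi)[Z_1]\|_{L_r}$. When $\xi=\sin Z$, the factors $\cos Z_s$ have been removed by contraction. Condition on $Z_1$, apply the same estimate to $DF(\cdot)[Z_1]$, and continue.
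\end{proof}

\subsection{A topological lemma}

Let $\mathbb Z_2^m$ act on $S=(S^{M-1})^m$ by changes of sign, and let $\mathcal S=\{t\in\R_+^m:\sum t_s=1\}$. The following statement combines the theorems of Borsuk--Ulam and Knaster--Kuratowski--Mazurkiewicz.

\begin{lemma}\label{lem:top}
Let $\phi_1,\dots,\phi_r:S\times\mathcal S\to\R$, with $r<M$, be continuous functions, each transforming according to a non-trivial character of $\mathbb Z_2^m$. Let $\kappa:S\times\mathcal S\to\mathcal S$ be continuous and invariant, with $\kappa_s(v,t)=0$ whenever $t_s=0$. Then at some point all the $\phi_a$ vanish and $\kappa=(\frac1m,\dots,\frac1m)$.
\end{lemma}

\begin{proof}
We use cohomology modulo 2. For $X=S/\mathbb Z_2^m$ we have
\[
H^*(X)=\mathbb F_2[x_1,\dots,x_m]/(x_1^M,\dots,x_m^M).
\]
Each $\phi_a$ is a section of a line bundle over $X\times\mathcal S$ whose first Stiefel--Whitney class $\chi_a$ is a non-zero linear form in the $x_s$. Since $r<M$, the product $\chi=\chi_1\cdots\chi_r$ is not zero.

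Let $\theta$ generate $H^{m-1}(\mathcal S,\partial\mathcal S)$. The linear homotopy from $\kappa$ to the projection onto $\mathcal S$ maps $X\times\partial\mathcal S$ into $\partial\mathcal S$. Hence $\chi\smile\kappa^*\theta=\chi\times\theta\neq0$.

On the other hand, $\chi_a$ comes from cohomology relative to the open set $\{\phi_a\ne0\}$. Likewise, $\kappa^*\theta$ comes from cohomology relative to $\{\kappa\ne(\frac1m,\dots,\frac1m)\}$. If these sets covered $X\times\mathcal S$, the product would vanish.
\end{proof}

\section{Reduction to decoupled forms}

Fix $q\ge2$ and a system $e=(e_1,\dots,e_m)$ of vectors in $\R^n$. Put $P_e(x)=P(\sum x_se_s)$, and write $P_e(x)=B_e(x^{\otimes d})$ with $B_e$ symmetric. For $\zeta\in\R^m$, let $\Delta\zeta$ be the diagonal matrix with diagonal $\zeta$, regarded as a tensor of order two.

Let $\eta_1,\dots,\eta_{2d}$ be independent copies of $\sin Z$. For $\lambda\in[0,\delta_0]^{2d}$ and $0\le h\le d$ we set
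\[
\Sigma(\lambda)=\mathrm{Id}+\sum_{a=1}^{2d}\lambda_a\Delta\eta_a,\qquad\Omega_h(\lambda)=\E\,\Sigma(\lambda)^{\otimes h}.
\]
The diagonal entries of $\Sigma(\lambda)$ lie in $[\frac12,\frac32]$. The tensor $\Omega_h(\lambda)$ is a symmetric polynomial in $\lambda$ of degree at most $d$, so each of its monomials involves at most $d$ variables. By symmetry and interpolation,
\begin{equation}\label{eq:omega}
\Omega_h(\lambda)=\sum_{\mu\in\Lambda}a_\mu(\lambda)\,\Omega_h(\mu),\qquad|a_\mu(\lambda)|\le C,\qquad\text{where }\Lambda=\mathbb G^d\times\{0\}^d.
\end{equation}

A \emph{type} is a triple $\omega=(j,l,\mu)$ such that $j,l\ge0$ are integers, $h=(d-j-2l)/2$ is a non-negative integer, and $\mu\in\Lambda$. There are at most $C$ types. To each we associate the $Y$-valued multilinear form
\[
B_\omega(g,\zeta)=B_e\big(g_1\otimes\dots\otimes g_j\otimes\Delta\zeta_1\otimes\dots\otimes\Delta\zeta_l\otimes\Omega_h(\mu)\big).
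\]
The two quantities to be compared are
\[
\Phi=\max_\omega\|B_\omega\|_{L_q},\qquad\Psi=\max_\omega\big\|\,\E_g\|B_\omega\|\,\big\|_{L_q}.
\]
Clearly $\Psi\le\Phi$. A reverse inequality means that the $q$-th moment can be attained by a deviation of the $\zeta$'s alone, that is, by a change of covariance.

\begin{proposition}\label{prop:red}
Assume that $0<\Phi\le C_0\Psi$. Then there is a positive definite diagonal matrix $\Sigma$ such that
\[
\|P_e(\Sigma^{1/2}Z)\|_{L_q}\le C'\,\E\|P_e(\Sigma^{1/2}Z)\|,
\]
where $C'$ depends only on $d$ and $C_0$.
\end{proposition}

\begin{proof}
Write $U(\Sigma)=\|P_e(\Sigma^{1/2}Z)\|_{L_q}$ and $L(\Sigma)=\E\|P_e(\Sigma^{1/2}Z)\|$. In this proof the constants may also depend on $C_0$.

\smallskip\noindent{\it Step 1} (a fixed covariance). Let $\Sigma$ be diagonal with entries in $[\frac12,\frac32]$. For $0\le j\le d$ with $d-j$ even, put
\[
H_j(\Sigma)=B_e\big(g_1\otimes\dots\otimes g_j\otimes\Sigma^{\otimes(d-j)/2}\big).
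\]
We claim that
\begin{equation}\label{eq:UL}
U(\Sigma)\le C\sum_j\|H_j(\Sigma)\|_{L_q},\qquad L(\Sigma)\ge c\max_j\E\|H_j(\Sigma)\|.
\end{equation}
Let $X_0,X_1,\dots$ be independent copies of $\Sigma^{1/2}Z$. By Wick's formula, $\E X_0^{\otimes2t}$ may be replaced inside $B_e$ by $(2t-1)!!\,\Sigma^{\otimes t}$, while the odd moments vanish. The first estimate thus follows from Lemma \ref{lem:iter} and contraction.

For the second, let $t\in\mathbb G^j$. The vector $X(t)=\sqrt{1-|t|^2}\,X_0+\sum_{a\le j}t_aX_a$ has the law of $X_0$. The expression $\E_{X_0}P_e(X(t))$ is a polynomial in $t$ of degree at most $d$. Its coefficient of $t_1\cdots t_j$ is a positive integer multiple of $B_e(X_1\otimes\dots\otimes X_j\otimes\Sigma^{\otimes(d-j)/2})$. Interpolation, Jensen's inequality and contraction complete the proof of \eqref{eq:UL}.

\smallskip\noindent{\it Step 2} (the upper bound). Condition on $g$ and apply Lemma \ref{lem:iter} to $H_j(\Sigma(\lambda))$, as a polynomial in $(\eta_1,\dots,\eta_{2d})$. The term of order $l$ has the law of a bounded multiple of
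\[
B_e\big(g_1\otimes\dots\otimes g_j\otimes\Delta\zeta_1\otimes\dots\otimes\Delta\zeta_l\otimes\Omega_h(\lambda)\big).
\]
By \eqref{eq:omega} and \eqref{eq:UL},
\begin{equation}\label{eq:upper}
\|U(\Sigma(\lambda))\|_{L_q}\le C\Phi\qquad\text{for all }\lambda\in[0,\delta_0]^{2d}.
\end{equation}

\smallskip\noindent{\it Step 3} (the lower bound). Let $\omega=(j,l,\mu)$ attain the maximum in $\Psi$. For $0\le t\le l$, let $\Psi_t$ be the value of $\|\E_g\|B_\omega\|\|_{L_q}$ after $\zeta_1,\dots,\zeta_t$ have been replaced by $\eta_{d+1},\dots,\eta_{d+t}$. Then $\Psi_0=\Psi$, and $\Psi_t\le\Phi$ by contraction.

\smallskip\noindent{\it Claim.} $\Psi_{t-1}\le CR\Psi_t+C\Phi/R$ for all $R\ge1$ and $1\le t\le l$.

\smallskip
Split each coordinate of $\zeta_t$ according to whether its modulus exceeds $R$. By contraction, the bounded part contributes at most $CR\Psi_t$. The other part has coordinates of modulus at most $\zeta_{t,s}^2/R$.

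For standard Gaussian variables, $gg'$ has the law of $(g^2-g'^2)/2$, and $\E|gg'|=2/\pi$. So Jensen's inequality gives, for any vectors $y_s$,
\[
\Big\|\sum\epsilon_sg_s^2y_s\Big\|_{L_q}\le\Big\|\sum\epsilon_s(g_s^2-g_s'^2)y_s\Big\|_{L_q}+\Big\|\sum\epsilon_sy_s\Big\|_{L_q}\le4\Big\|\sum g_sg_s'y_s\Big\|_{L_q}.
\]
The diagonal of $g\otimes g'$ is the average of $(\epsilon g)\otimes(\epsilon g')$ over all choices of signs. Therefore the unbounded part contributes at most $\frac CR\|B_{(j+2,l-1,\mu)}\|_{L_q}$. Here we have used contraction again to put back $\zeta_1,\dots,\zeta_{t-1}$. This proves the claim.

Optimizing in $R$ gives $\Psi_{t-1}\le C\sqrt{\Psi_t\Phi}$. Since $\Psi_0\ge\Phi/C_0$, it follows that $\Psi_l\ge c\Phi$.

Now fix the first $d$ coordinates of $\lambda$ to be those of $\mu$, and consider $\E_{\eta_1,\dots,\eta_d}H_j(\Sigma(\lambda))$ as a polynomial in the last $d$ coordinates. Its coefficient of $\lambda_{d+1}\cdots\lambda_{d+l}$ is $\frac{(l+h)!}{h!}B_\omega(g,\eta_{d+1},\dots,\eta_{d+l})$. By interpolation, Jensen's inequality and \eqref{eq:UL}, there is a $\lambda$ with
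\[
\|L(\Sigma(\lambda))\|_{L_q}\ge c\Psi_l\ge c_1\Phi.
\]
Comparing with \eqref{eq:upper}, we find a realization $\Sigma$ of $\Sigma(\lambda)$ with $U(\Sigma)\le CL(\Sigma)$.
\end{proof}

\section{Gaussian concentration for polynomials}

We now construct a system $e$ for which $\Phi\le C\Psi$, with $q$ of order $\log m$. We assume that $P(x)\neq0$ for $x\ne0$. Until the final subsection we also assume that $\|y\|=\max_{f\in\mathcal F}|f(y)|$ for a finite set $\mathcal F\subset Y^*$.

\subsection{Partial contractions}

Let $\omega=(j,l,\mu)$ and $1\le i\le j$, and write $z=(g_{i+1},\dots,g_j,\zeta_1,\dots,\zeta_l)$. Define tensors $T_f^{\omega,i}(z)$ of order $i$ by
\[
f(B_\omega)=\langle T^{\omega,i}_f(z),g_1\otimes\dots\otimes g_i\rangle,\qquad\text{and put}\quad\beta(\omega,i)=\big\|\max_f|T^{\omega,i}_f(z)|\big\|_{L_q}.
\]

The \emph{pattern} of a multi-index $I=(s_1,\dots,s_i)$ is the partition of $\{1,\dots,i\}$ in which $a$ and $b$ share a block exactly when $s_a=s_b$. A partition is \emph{even} if all its blocks have even size, and \emph{odd} otherwise. For $\nu=(\omega,i,\pi)$, let $T_f^\nu$ be obtained from $T_f^{\omega,i}$ by keeping only the entries with pattern $\pi$. We set
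\[
\alpha_\nu(z)=\max_f|T_f^\nu(z)|,\qquad\beta_\nu=\|\alpha_\nu\|_{L_q}.
\]
Then $\beta_\nu\le\beta(\omega,i)\le\sum_\pi\beta_{(\omega,i,\pi)}$.

\begin{lemma}\label{lem:basic}
For every system $e$ the following hold.
\begin{itemize}
\item[\rm i.] $\beta(\omega,i)\le C\Phi/\sqrt q$.
\item[\rm ii.] $\|B_\omega\|_{L_q}\le\Psi+C\sqrt q\,\beta(\omega,1)$, where the last term is absent if $j=0$.
\item[\rm iii.] $\big\|\max_f|\langle T_f^\nu(z),w_1\otimes\dots\otimes w_i\rangle|\big\|_{L_q}\le C\Phi$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) For fixed $z$, apply Lemma \ref{lem:gauss}(iv) to the largest of the tensors $T_f^{\omega,i}(z)$.

(ii) For fixed $\zeta$, apply \eqref{eq:poin} to $g\mapsto\max_f|f(B_\omega)|$. By symmetry, the gradient in each $g_a$ has $L_q$ norm at most $\beta(\omega,1)$.

(iii) We have $\mathbf 1_{\{s_a=s_b\}}=\E\epsilon_{s_a}\epsilon_{s_b}$, and changes of sign preserve the law of $(w_a,w_b)$. So multiplying the entries by this indicator does not increase the norm in question. The indicator of a pattern is a product of at most $d^2$ factors of the form $\mathbf 1_{\{s_a=s_b\}}$ or $1-\mathbf 1_{\{s_a=s_b\}}$.
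\end{proof}

We shall argue by induction on the pairs $(\omega,i)$. Write $(\omega',i')\prec(\omega,i)$ if either $j'-i'<j-i$, or $j'-i'=j-i$ and $j'>j$. This is a strict partial order on a set with at most $C$ elements. Let
\[
\beta^-(\omega,i)=\max\{\beta(\omega',i'):(\omega',i')\prec(\omega,i)\},
\]
the maximum of the empty set being $0$.

\subsection{Balanced systems}

When $\alpha_\nu(z)>0$, let $(p_f^\nu(z))_{f\in\mathcal F}$ be the probability vector proportional to $(2|T_f^\nu(z)|-\alpha_\nu(z))_+$. It charges only those $f$ with $|T_f^\nu(z)|\ge\alpha_\nu(z)/2$. For multi-indices $I,J$ of length $i$, define
\[
\Gamma^\nu_{I,J}=\E\Big[\alpha_\nu^{q-2}\sum_fp_f^\nu\,(T_f^\nu)_I(T_f^\nu)_J\Big],
\]
the integrand being $0$ when $\alpha_\nu=0$. Note that $\sum_I\Gamma^\nu_{I,I}\le\beta_\nu^q$.

\begin{proposition}\label{prop:bal}
If $n\ge Cm^{2d+1}$, there is a system $e$ of non-zero orthogonal vectors such that, for every $\nu$:
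\begin{itemize}
\item[\rm (a)] $\Gamma^\nu_{I,J}=0$ unless every index occurs an even number of times in $I$ and $J$ together;
\item[\rm (b)] $\sum_{I\ni s}\Gamma^\nu_{I,I}\le\frac1m(C\Phi/\sqrt q)^q$ for every $s\le m$.
\end{itemize}
\end{proposition}

We call such a system \emph{balanced}.

\begin{proof}
Take mutually orthogonal subspaces $V_1,\dots,V_m$ of $\R^n$ of dimension $M=\lfloor n/m\rfloor$. Consider the systems $e_s=t_sv_s$, where $v_s$ is a unit vector in $V_s$ and $t\in\mathcal S$. By dominated convergence, $\Gamma^\nu_{I,J}$ is a continuous function of $e$.

The tensors $\Delta\zeta$ and $\Omega_h(\mu)$, and the law of $g$, are invariant under changes of sign of the coordinates. So replacing each $e_s$ by $\epsilon_se_s$ multiplies $\Gamma^\nu_{I,J}$ by $\prod_{s\in I}\epsilon_s\prod_{s\in J}\epsilon_s$, where indices are counted with multiplicity. The entries that must vanish in (a) are those for which this character is non-trivial. There are at most $C_1m^{2d}<M$ of them.

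Let $\kappa_s=\sum_\nu\sum_{I\ni s}\Gamma^\nu_{I,I}$. This function is invariant, and it vanishes when $e_s=0$. It remains to check that $\sum_s\kappa_s>0$. Take $j=i=d$ and the partition with one block. The entries of $T_f^\nu$ are then the numbers $f(P(e_s))$, which are not all zero.

Lemma \ref{lem:top}, applied to $\kappa/\sum_s\kappa_s$, now gives a system satisfying (a) for which all the $\kappa_s$ are equal and positive. In particular $e_s\neq0$ for all $s$. Finally, $\kappa_s\le\frac dm\sum_\nu\beta_\nu^q$, so (b) follows from Lemma \ref{lem:basic}(i).
\end{proof}

\subsection{Even patterns}

\begin{lemma}\label{lem:even}
If $\nu=(\omega,i,\pi)$ and $\pi$ is even, then $\beta_\nu\le C\big(\beta^-(\omega,i)+\Psi/\sqrt q\big)$.
\end{lemma}

\begin{proof}
By the symmetry of $B_e$ we may assume that each of the pairs $\{1,2\},\{3,4\},\dots$ lies in a block of $\pi$. Let $\omega'=(j-i,l+i/2,\mu)$, and let $\zeta'$ denote its $i/2$ additional variables. Then
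\[
|T_f^\nu(z)|^2\le\sum_{s_1,\dots,s_{i/2}}T_f^{\omega,i}(z)^2_{s_1s_1s_2s_2\dots}=\E_{\zeta'}f\big(B_{\omega'}(z,\zeta')\big)^2.
\]
Lemma \ref{lem:gauss}(iv) gives $\sqrt q\,\beta_\nu\le C\|B_{\omega'}\|_{L_q}$. Now use Lemma \ref{lem:basic}(ii), noting that $(\omega',1)\prec(\omega,i)$ if $j>i$.
\end{proof}

\subsection{Odd patterns}

This is the main estimate. For a balanced system, the almost norming tensors point in many different directions. We show that a power of $m$ of them can be seen at a single point, and then apply Sudakov's inequality.

\begin{lemma}\label{lem:odd}
There is $\tau_0=\tau_0(d)>0$ with the following property. Let $m\ge C$, let $q=\tau\log m\ge2$ with $\tau\le\tau_0$, and let $e$ be balanced. If $\nu=(\omega,i,\pi)$ and $\pi$ is odd, then
\[
\beta_\nu\le C\big(\beta^-(\omega,i)+\Phi/\sqrt{\log m}\big).
\]
The constants do not depend on $\tau$.
\end{lemma}

\begin{proof}
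We drop $\nu$ from the notation. By the symmetry of $B_e$ we may assume that $1$ lies in a block of $\pi$ of odd size. We may also assume that $\beta>0$, and we rescale $P$ so that $\beta=1$.

Let $L$ be a large constant, to be fixed in Step 2. If $\beta^-(\omega,i)\ge1/L$ or $\Phi\ge\sqrt{\log m}$, there is nothing to prove. So we assume the contrary, and we have to show that $\Phi\ge c\sqrt{\log m}$. For small $\tau_0$, Proposition \ref{prop:bal}(b) gives
\begin{equation}\label{eq:mass}
\sum_{I\ni s}\Gamma_{I,I}\le\frac1m\big(C/\sqrt\tau\big)^{\tau\log m}\le m^{-1/2},\qquad\sum_I\Gamma_{I,I}\le1.
\end{equation}

Add to $z$ one more standard Gaussian coordinate, on which the $T_f$ do not depend. Use it to select a functional $f(z)$ with conditional law $(p_f)$. Write $w=(w_2,\dots,w_i)$. For a tensor $T$ of order $i$, let $T[w]\in\R^m$ be its contraction with $w_2\otimes\dots\otimes w_i$ in the last $i-1$ places. Put
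\[
v(z,w)=T_{f(z)}(z)[w].
\]

\smallskip\noindent{\it Step 1} (independent samples are almost orthogonal). Let $z^*$ be an independent copy of $z$. We claim that
\begin{equation}\label{eq:orth}
\E\big[\alpha(z)^{q-2}\alpha(z^*)^{q-2}\langle v(z,w),v(z^*,w)\rangle^2\big]\le Cm^{-1/2}.
\end{equation}
The left side equals $\sum_{s,t}\E_wQ_{st}(w)^2$, where
\[
Q_{st}(w)=\E_z[\alpha^{q-2}v_sv_t]=\sum_{I,J}\Gamma_{(s,I),(t,J)}\,w_Iw_J .
\]
Here $I,J$ have length $i-1$, and $w_I$ is the corresponding entry of $w_2\otimes\dots\otimes w_i$.

In a non-zero term, $(t,J)$ has pattern $\pi$, so $t$ occurs in it an odd number of times. By Proposition \ref{prop:bal}(a), $t$ must also occur in $(s,I)$. Likewise $s$ occurs in $(t,J)$. Let $v_s^{(t)}$ be the part of $v_s$ that comes from multi-indices $(s,I)$ containing $t$. We have shown that $Q_{st}=\E_z[\alpha^{q-2}v_s^{(t)}v_t^{(s)}]$.

Let $\kappa_{st}=\E[\alpha^{q-2}(v_s^{(t)})^2]$. This is the sum of $\Gamma_{(s,I),(s,I)}$ over the same multi-indices. By Minkowski's inequality, Lemma \ref{lem:gauss}(i) and the Cauchy--Schwarz inequality,
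\[
\|Q_{st}\|_{L_2(w)}\le\E_z\big[\alpha^{q-2}\|v_s^{(t)}\|_{L_4(w)}\|v_t^{(s)}\|_{L_4(w)}\big]\le C\sqrt{\kappa_{st}\kappa_{ts}}.
\]
By \eqref{eq:mass} we have $\kappa_{ts}\le m^{-1/2}$ and $\sum_{s,t}\kappa_{st}\le d$. This proves \eqref{eq:orth}.

\smallskip\noindent{\it Step 2} (stability under noise). Let $\tilde z$ be an independent copy of $z$, and put
\[
\mathcal E(z)=\max_f\big(\E_{\tilde z}|T_f(z+\tilde z)-T_f(z)|^2\big)^{1/2}.
\]
By multilinearity, $T_f(z+\tilde z)-T_f(z)$ is a sum of at most $2^d$ terms. In each of them, $a$ of the $g$'s and $b$ of the $\zeta$'s are taken from $\tilde z$, with $a+b\ge1$. The mean square of such a term over $\tilde z$ is the sum of the squares of some of the entries of $T_f^{\omega',i'}$, evaluated at the remaining variables, where
\[
\omega'=(j+2b,l-b,\mu),\qquad i'=i+a+2b.
\]
Since $(\omega',i')\prec(\omega,i)$, we get $\|\mathcal E\|_{L_q}\le C\beta^-(\omega,i)\le C/L$.

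For a small $\delta>0$, let $A=\{z:\alpha(z)\ge\frac12,\ \mathcal E(z)\le\delta\alpha(z)\}$. If $L$ is large in terms of $\delta$, then
\[
\E[\alpha^q\mathbf 1_{A^c}]\le2^{-q}+(C/\delta L)^q\le\tfrac12 .
\]
Lemma \ref{lem:gauss}(i) gives $\|\alpha\|_{L_{2q}}\le C$. Hence $\gamma(A)\ge C^{-q}$ by the Cauchy--Schwarz inequality.

Let $z'=(z+\tilde z)/\sqrt2$ and $x(z,z',w)=T_{f(z)}(\sqrt2z')[w]$. Call the triple $(z,z',w)$ \emph{good} if
\[
z\in A,\qquad|v|\ge\alpha(z)/4,\qquad|x-v|\le\alpha(z)/200.
\]
Fix $z\in A$. Since $\E_w|v|^2\ge\alpha^2/4$, the second condition has probability at least $c_0=c_0(d)$, by Lemma \ref{lem:gauss}(i) and the Paley--Zygmund inequality. Since $\E_{\tilde z,w}|x-v|^2\le\delta^2\alpha^2$, the third fails with probability at most $(200\delta)^2$. We fix $\delta$ so that this is at most $c_0/2$, and then we fix $L$. For small $\tau_0$, the probability $p$ of a good triple satisfies
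\begin{equation}\label{eq:p}
p\ge C^{-q}\ge m^{-1/300}.
\end{equation}

\smallskip\noindent{\it Step 3} (correlated samples are separated). Let $A_w=\{z\in A:|v(z,w)|\ge\frac18\}$. Write $\angle(z_1,z_2)$ for the angle between $v(z_1,w)$ and $v(z_2,w)$. By \eqref{eq:orth} and Markov's inequality, for small $\tau_0$ and large $m$,
\begin{equation}\label{eq:angle}
\Pb\big(z,z^*\in A_w,\ \angle(z,z^*)<\pi/3\big)\le C4^qm^{-1/2}\le m^{-1/4}.
\end{equation}
Now take $z'$ standard Gaussian and $z_a=(z'+\tilde z_a)/\sqrt2$, where the $\tilde z_a$ are independent copies of $z'$.

\smallskip\noindent{\it Claim.} $\Pb\big(z_1,z_2\in A_w,\ \angle(z_1,z_2)\le\pi/20\big)\le3m^{-1/25}$.

\smallskip
We use random hyperplanes together with hypercontractivity, as in the study of locality-sensitive hashing \cite{Ch,MNP}. Take $t=\lceil\frac12\log m\rceil$ independent uniformly random hyperplanes through the origin of $\R^m$. Partition $A_w$ into cells $A_\sigma$ according to the side of each hyperplane on which $v(z,w)$ lies. Two points at angle $\vartheta$ fall in the same cell with probability $(1-\vartheta/\pi)^t$.

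Given $w$ and the hyperplanes, Lemma \ref{lem:gauss}(ii) and H\"older's inequality bound the probability that $z_1$ and $z_2$ lie in a common cell by
\[
\sum_\sigma\gamma(A_\sigma)^{4/3}\le\Big(\sum_\sigma\gamma(A_\sigma)^2\Big)^{1/3}.
\]
The last sum is the probability that the independent points $z,z^*$ lie in a common cell. By \eqref{eq:angle}, its expectation is at most $(2/3)^t+m^{-1/4}\le2m^{-1/5}$. So the probability in the claim is at most
\[
(20/19)^t(2m^{-1/5})^{1/3}\le3m^{-1/25}.
\]

\smallskip\noindent{\it Step 4} (conclusion). Take $r=\lceil m^{1/100}\rceil$ points $z_1,\dots,z_r$ as in Step 3. Each triple $(z_a,z',w)$ has the law considered in Step 2, so it is good with probability $p$. Hence, with probability at least $p/2$, at least $pr/2$ of these triples are good.

A good triple has $z_a\in A_w$. By the claim, the probability that two good triples form an angle at most $\pi/20$ is at most $3r^2m^{-1/25}\le12m^{-1/50}$. By \eqref{eq:p}, for large $m$ this is at most $p/4$, and also $pr/2\ge m^{1/200}$.

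For a good triple, $|v|\ge\frac18$ and $|x-v|\le|v|/50$. So the vectors $x$ of two good triples that form an angle greater than $\pi/20$ are at distance at least $c$. We conclude that, for $(z',w)$ in a set of probability at least $p/4$, the set $\{T_f(z')[w]:f\in\mathcal F\}$ contains $m^{1/200}$ points that are $c$-separated. For such $(z',w)$, Sudakov's inequality gives
\[
\E_{w_1}\max_f|\langle T_f(z'),w_1\otimes\dots\otimes w_i\rangle|\ge c\sqrt{\log m}.
\]
By Lemma \ref{lem:basic}(iii) and \eqref{eq:p}, $\Phi\ge c(p/4)^{1/q}\sqrt{\log m}\ge c_1\sqrt{\log m}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:conc}}

The moment estimate is stable under passing to a $2$-equivalent norm on $Y$. So in proving it we may assume that the norm is given by a finite set $\mathcal F$. Let $m=\lfloor cn^{1/(2d+1)}\rfloor$ and $q=\tau\log m$, and let $e$ be a balanced system. Lemmas \ref{lem:even} and \ref{lem:odd} give
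\[
\beta(\omega,i)\le C\Big(\beta^-(\omega,i)+\frac\Psi{\sqrt q}+\frac\Phi{\sqrt{\log m}}\Big).
\]
By induction along $\prec$, the same holds without the term $\beta^-$, with a larger $C$. Lemma \ref{lem:basic}(ii) now yields
\[
\Phi\le C\Psi+C\sqrt\tau\,\Phi ,
\]
where $C$ does not depend on $\tau$. We fix $\tau=\tau(d)\le\tau_0$ so that $C\sqrt\tau\le\frac12$. For $n\geq C$ we then have $q\ge2$ and $0<\Phi\le C\Psi$. Proposition \ref{prop:red} gives the moment estimate, with $ux=\sum_s(\Sigma^{1/2}x)_se_s$.

We return to the original norm. Put $F=P\circ u$ and $E=\E N(Z)$, and let $D(x)$ be the operator norm of $DF(x):\ell_2^m\to Y$. Then $|\nabla N|\le D$ almost everywhere.

The map $\varphi\mapsto F(Z\cos\varphi+Z_1\sin\varphi)$ is a trigonometric polynomial of degree at most $d$ with values in $L_q(Y)$, and its norm is constant. Bernstein's inequality gives
\[
\|DF(Z)[Z_1]\|_{L_q}\le d\,\|F(Z)\|_{L_q}\le CE .
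\]
Applying a norming functional for each fixed $Z$, we see that the left side is at least $c\sqrt q\,\|D(Z)\|_{L_q}$. Together with Lemma \ref{lem:gauss}(i), this shows that
\begin{equation}\label{eq:grad}
\|\nabla N(Z)\|_{L_r}\le\frac{CE}{\sqrt q}\max\{1,r/q\}^{d/2},\qquad r\ge2.
\end{equation}
By \eqref{eq:poin}, $\|N(Z)-E\|_{L_r}\le C\sqrt{r/q}\,E$ for $2\le r\le q$. Markov's inequality with $r=c\eps^2q$ gives the concentration estimate, which is trivial if this $r$ is less than $2$. \qed

\section{The critical dimension for polynomials}

We first prove the random version of Theorem \ref{thm:dvo}. The chaining follows \cite{S1} and \cite{PVZ}.

\begin{theorem}\label{thm:random}
Let $P$, $u$ and $N$ be as in Theorem \ref{thm:conc}, let $0<\eps<1$ and let $1\le k\le c\eps^2\log n$. If $G$ is an $m\times k$ standard Gaussian matrix, then with probability at least $1-\exp(-c\eps^2\log n)$,
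\[
(1-\eps)\E N(Z)\le\|P(uG\theta)\|\le(1+\eps)\E N(Z)\qquad\text{for all }\theta\in S^{k-1}.
\]
\end{theorem}

\begin{proof}
Let $2k\le r\le q$ and $E=\E N(Z)$. Let $\mathcal N_0$ consist of one point of $S^{k-1}$. For $j\ge1$, let $\mathcal N_j$ be an $e^{-j}$-net of $S^{k-1}$ with at most $(3e^j)^k$ points. For $a\in\mathcal N_j$, let $a'$ be a nearest point of $\mathcal N_{j-1}$.

Using \eqref{eq:incr} and \eqref{eq:grad} with the exponent $jr$, we get
\[
\Big\|\max_{a\in\mathcal N_j}|N(Ga)-N(Ga')|\Big\|_{L_r}\le|\mathcal N_j|^{1/(jr)}\,Ce^{-j}\sqrt{jr}\,\frac{j^{d/2}E}{\sqrt q}\le Ce^{-j}j^{d}\sqrt{\frac rq}\,E.
\]
Sum over $j$ and add the deviation at the point of $\mathcal N_0$. This gives
\[
\Big\|\sup_{\theta\in S^{k-1}}|N(G\theta)-E|\Big\|_{L_r}\le C\sqrt{r/q}\,E.
\]
Now apply Markov's inequality with $r=c_1\eps^2q$. This choice is admissible if the constant in the assumption on $k$ is small enough.
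\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dvo}]
If $c$ is small, the assumption $1\le k\le c\eps^2\log n$ forces $n\ge C$. Suppose first that $P(x)\ne0$ for $x\ne0$. Theorem \ref{thm:random}, applied with $2k$ and $\eps/3$, gives a linear map $A:\R^{2k}\to\R^n$ and $\lambda_0>0$ such that
\[
\lambda_0|\theta|^d\le\|P(A\theta)\|\le(1+\eps)\lambda_0|\theta|^d,\qquad\theta\in\R^{2k}.
\]
In particular $A$ is injective. Every ellipsoid in $\R^{2k}$ has a $k$-dimensional spherical section \cite{Dv}. So $|A\theta|$ is a multiple of $|\theta|$ on some $k$-dimensional subspace, and we take $F$ to be its image under $A$.

For a general $P$, consider the polynomial $x\mapsto(P(x),\delta x^{\otimes d})$, whose norm we take to be $\max\{\|P(x)\|,\delta|x|^d\}$. The first case gives a subspace $F_\delta$ and a number $\lambda_\delta$, which stays bounded as $\delta\to0$. By compactness of the Grassmann manifold, we may pass to a limit along a sequence $\delta\to0$.
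\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:body}]
Since the origin is an interior point of $K$, the map $P=(P_i)_{i\in\mathcal I}$ is a homogeneous polynomial with values in $\ell_\infty(\mathcal I)$. We have $K=\{\|P\|\le1\}$. The two alternatives correspond to $\lambda=0$ and $\lambda>0$ in Theorem \ref{thm:dvo}.
\end{proof}

Finally, we check that the result is sharp.

\begin{proposition}[Optimality]
For every $d$, the order $\log n$ in Theorem \ref{thm:dvo} cannot be improved. For odd $d$, the case $\lambda=0$ cannot be excluded.
\end{proposition}

\begin{proof}
The polynomial $P(x)=(x_1^d,\dots,x_n^d)\in\ell_\infty^n$ has $\|P(x)\|=\|x\|_\infty^d$. Subspaces of $\ell_\infty^n$ that are $2$-Euclidean have dimension at most $C\log n$, see \cite{MS}. A scalar polynomial of odd degree vanishes somewhere on every great circle, which forces $\lambda=0$ when $k\ge2$.
\end{proof}

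\section{Further remarks and questions}

\noindent{\bf 1. One-sided inequalities.} Corollary \ref{cor:body} fails if $|P_i|\le1$ is replaced by $P_i\le1$, already for $d=2$. Let $h$ be even, $2$-homogeneous, and smooth and positive away from the origin. For large $L$, the function $h+L|x|^2$ is the square of a norm. So $h$ is a supremum of quadratic forms $\langle a,x\rangle^2-L|x|^2$, and every smooth symmetric star body is cut out by one-sided quadratic inequalities.

Such a body need not have any almost circular section. The function $\psi(x)=\sum_s\exp(x_s^2)$ is not constant on any great circle, because its analytic continuation in the angle is unbounded. By compactness, for large $R$ the function $h=2+\cos(R\psi)$ takes both values $1$ and $3$ on every great circle.

\medskip\noindent{\bf 2. Polynomials between Banach spaces.} Let $X$ be an infinite-dimensional real normed space and let $P:X\to Y$ be a homogeneous polynomial of degree $d$. Apply Dvoretzky's theorem to $X$, and then Theorem \ref{thm:dvo}. For every $k$ and $\eps$ we obtain a $k$-dimensional $(1+\eps)$-Euclidean subspace of $X$ on which
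\[
\lambda\|x\|^d\le\|P(x)\|\le(1+\eps)\lambda\|x\|^d
\]
for some $\lambda\ge0$.

\medskip\noindent{\bf 3. The dependence on $\eps$.} We do not know whether Theorem \ref{thm:dvo} holds with $k\simeq_d\log n/\log\frac1\eps$, as it does for $d=1$. The argument of \cite{KM} applies the Brunn--Minkowski inequality to the set of linear maps that send the Euclidean ball into $K$. For the bodies \eqref{eq:body} this set is not convex.

\medskip\noindent{\bf 4. Finite cotype.} The logarithm in Lemma \ref{lem:odd} comes from Sudakov's inequality, which is sharp in $\ell_\infty^n$. Can the dimension in Theorem \ref{thm:dvo} be taken to be a power of $n$ when $Y$ has finite cotype?

\end{document}
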